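\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\rd}{\bR^d}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
A window in $M^1(\rd)$ can generate a Gabor frame only over lattices of
volume less than one. We prove that this condition is also sufficient on an
open and dense set of lattices, for two large classes of windows. In every
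dimension, the first class contains all compactly supported windows $g$ for
which the set $\{g\neq0\}$ is convex, semialgebraic, or smoothly bounded, and
hence all splines. In dimension one, the second class consists of all
exponentially decaying windows whose support is an interval. No positivity,
analyticity, or minimal size of the support is required. For the first class
we also obtain compactly supported dual windows over a dense set of lattices.
\end{abstract}

\title{Gabor Frames over Generic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gabor frame, frame set, density theorem, spline, dual window,
winding number}
\maketitle

\section{Introduction}

A homogeneous linear system with more equations than unknowns has, as a rule,
only the trivial solution. For a finite system with free coefficients this is
obvious. It is far from obvious for an infinite system whose coefficients
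depend on only a few parameters.

Gabor frames lead to a system of the second kind. By a theorem of
Gr\"ochenig~\cite{G07}, the time-frequency shifts of a window $g\in M^1(\rd)$
along a lattice $\Lambda\subseteq\bR^{2d}$ form a frame exactly when the
equations $\langle F,\pi(\lambda)g\rangle=0$, $\lambda\in\Lambda$, have no
non-zero solution $F\in M^\infty(\rd)$. There are more equations than
unknowns when $\vol(\Lambda)<1$, and this condition is necessary. A basic
problem of the subject is to understand, for a \emph{given} window, how far it
is from being sufficient. We refer to the survey~\cite{G14}.

For the Gaussian in dimension one the condition is
sufficient~\cite{Lyu,SW}. Most other sharp results concern rectangular
lattices $\alpha\bZ\times\beta\bZ$ in the plane and windows with a special
structure. They cover indicator functions of intervals~\cite{DS}, classes of
rational functions~\cite{BKL}, totally positive functions~\cite{TP}, and the
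first Hermite function~\cite{FP}. For the first Hermite function all lattices
of rational volume are understood~\cite{LST}, and other polynomial multiples
of the Gaussian are studied in~\cite{Lem}. Belov and Kulikov~\cite{BK} treat
certain compactly supported windows for irrational $\alpha\beta$.

Much less is known for $d\geq2$. For the Gaussian, Luef and Wang~\cite{LW}
obtain frames over almost all lattices of volume less than $d!/d^d$. For a
given lattice one can often construct a suitable window~\cite{PRW,JL}, but
some lattices of volume less than one admit no window in $M^1$ at
all~\cite{DLT,CP}.

We show that for most of the windows in common use the count of equations
gives the right answer, except on a closed, nowhere dense set of lattices.
This holds for all compactly supported splines and the usual bump functions in
every dimension. In dimension one it holds for every exponentially decaying
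window whose support has no gaps. To our knowledge, such a statement was not
known for any compactly supported window, nor for any explicit window in
dimension $d\geq 2$.

The proofs never estimate a frame bound. We assume that the equations have
solutions and study how these depend on the lattice. For a compactly supported
window the solutions form a vector bundle, and a winding number forces its
rank to be zero. For a window with exponential decay we use a maximum
principle with slowly varying weights.

Section~2 contains the definitions and the results that we quote. The main
theorems are stated and discussed in Section~3 and proved in Sections~4
and~5. Section~6 gives examples and lists what remains open.

\section{Gabor Frames and Lattices --- Basic Definitions}

We write $e(u)=e^{2\pi iu}$ and $\pi(x,\xi)f(t)=e(\xi\cdot t)f(t-x)$. The unit
circle, the open unit disc and the punctured plane are $\bT$, $\bD$ and
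$\bC^*$. The set $\cL$ of lattices $\Lambda=A\bZ^{2d}$ carries the quotient
topology from $\mathrm{GL}(2d,\bR)$. We put $\vol(\Lambda)=|\det A|$ and
$\cL_{<1}=\{\Lambda\in\cL:\vol(\Lambda)<1\}$.

\begin{definition}
The Gabor system $\cG(g,\Lambda)=\{\pi(\lambda)g:\lambda\in\Lambda\}$ is a
\emph{frame} if $\sum_{\lambda}|\langle f,\pi(\lambda)g\rangle|^2\asymp
\|f\|_2^2$ on $L^2(\rd)$. The \emph{frame set} of $g$ is
\[
 \cF(g)=\{\Lambda\in\cL:\cG(g,\Lambda)\text{ is a frame}\}.
\]
A function $\gamma$ is a \emph{dual window} if
$f=\sum_\lambda\langle f,\pi(\lambda)g\rangle\pi(\lambda)\gamma$ for all
$f\in L^2(\rd)$.
\end{definition}

\textbf{Modulation Spaces.} Let $\varphi$ be the Gaussian. The space $M^p$
consists of the tempered distributions $F$ for which
$z\mapsto\langle F,\pi(z)\varphi\rangle$ belongs to $L^p(\bR^{2d})$. We use
the following facts from~\cite{book}. The space $M^1$ is separable, and its
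dual is $M^\infty$. Time-frequency shifts act isometrically on both spaces and
strongly continuously on $M^1$. Functions in $M^1$ are continuous, and
restriction to a coset of a lattice is bounded from $M^1$ to $\ell^1$. A
compactly supported function is in $M^1$ exactly when its Fourier transform is
integrable.

For a fixed window $g\in M^1$ put
\[
 \cK(\Lambda)=\{F\in M^\infty:\langle F,\pi(\lambda)g\rangle=0
 \text{ for all }\lambda\in\Lambda\}.
\]
This space is weak$^*$-closed and invariant under $\pi(\Lambda)$.

\begin{tm}\label{known}
Let $g\in M^1(\rd)$, $g\neq0$.
\begin{itemize}
\item[(a)] \textup{(\cite[Thm.~3.1]{G07})} $\Lambda\in\cF(g)$ if and only if
$\cK(\Lambda)=\{0\}$.
\item[(b)] \textup{(\cite{FK}, see also \cite{G14})} $\cF(g)$ is an open
subset of $\cL_{<1}$.
\end{itemize}
\end{tm}

We will use the following form of Beurling's method of weak limits. If
$\|F\|_{M^\infty}=1$, then for a suitable $\mu\in\Lambda$ the distribution
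$F'=\pi(\mu)F$ satisfies
\begin{equation}\label{centered}
 |\langle F',\pi(z)\varphi\rangle|\geq1/2\quad
 \text{for some $z$ in a fixed compact set.}
\end{equation}
Every sequence of unit vectors with this property has a subsequence with a
non-zero weak$^*$ limit.

\begin{lemma}\label{eigen}
Assume that $\cK(\Lambda)\neq\{0\}$ and that
$\pi(\lambda_1),\dots,\pi(\lambda_m)$ commute, where $\lambda_i\in\Lambda$.
Then these operators have a joint eigenvector in $\cK(\Lambda)$.
\end{lemma}

\begin{proof}
Inductively, let $X\subseteq\cK(\Lambda)$ be a non-zero joint eigenspace of
the first $i-1$ operators. It is closed and invariant under $\pi(\lambda_i)$.
A boundary point $c$ of the spectrum of $\pi(\lambda_i)|_X$ is an approximate
eigenvalue, so there are unit vectors $F_n\in X$ with
$\|\pi(\lambda_i)F_n-cF_n\|\to0$. Shift $F_n$ so that \eqref{centered} holds.
This only multiplies the eigenvalues and $c$ by unimodular numbers. Along a
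subsequence these numbers converge, and a weak$^*$ limit is a joint
eigenvector of the first $i$ operators.
\end{proof}

\textbf{Sheared Lattices.} Let $\Delta,\Gamma$ be lattices in $\rd$, let
$\Gamma^*$ be the dual lattice of $\Gamma$, and let $B$ be any real
$d\times d$ matrix. We set
\[
 \Lambda(\Delta,\Gamma,B)=\{(x,Bx+\eta):x\in\Delta,\ \eta\in\Gamma^*\}.
\]
This lattice has volume $\vol(\Delta)/\vol(\Gamma)$.

A joint eigenvector $F\in M^\infty$ of the modulations $\pi(0,\eta)$,
$\eta\in\Gamma^*$, is annihilated by all functions
$u\mapsto e(\eta\cdot(u-t))-1$ for some $t\in\rd$. Hence
$F=\sum_{y\in\Gamma}f(y)\delta_{t+y}$, and testing with translates of a bump
function shows that $f$ is bounded. Such an $F$ belongs to
$\cK(\Lambda(\Delta,\Gamma,B))$ if and only if
\begin{equation}\label{RS}
 \sum_{y\in\Gamma}\overline{g(t+y-x)}\,e(-y\cdot Bx)\,f(y)=0
 \qquad\text{for all }x\in\Delta .
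\end{equation}
The matrix of this system is a sheared Ron--Shen matrix~\cite{RS}.
Theorem~\ref{known}(a) and Lemma~\ref{eigen} give the following criterion.

\begin{lemma}\label{crit}
If \eqref{RS} has no non-zero bounded solution for any $t\in\rd$, then
$\Lambda(\Delta,\Gamma,B)\in\cF(g)$.
\end{lemma}

Sheared lattices with fine $\Delta$ and $\Gamma$ approximate every lattice.

\begin{tm}[Kleinbock--Weiss]\label{KW}
Let $\kappa>0$, and let $\mathcal U$ be a non-empty, relatively open set of
lattices of volume $\kappa^d$. There is $\eps>0$ with the following property.
If $\Gamma=\delta_1\bZ\times\dots\times\delta_d\bZ$ with
$0<\delta_i<\eps$, then $\Lambda(\kappa\Gamma,\Gamma,B)\in\mathcal U$ for some
matrix $B$.
\end{tm}

Indeed, by \cite[Thm.~2.2]{KW}, restated in \cite[Thm.~1.2]{KM}, the lattices
\[
 \operatorname{diag}(e^{t_1},\dots,e^{t_d},e^{-t_1},\dots,e^{-t_d})
 \begin{pmatrix}I&Y\\0&I\end{pmatrix}\bZ^{2d},\qquad Y\in[0,1]^{d\times d},
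\]
become equidistributed among the lattices of volume one as
$\min t_i\to\infty$. Take $e^{-t_i}=\kappa^{1/2}\delta_i$, multiply the
lattices by $\kappa^{1/2}$, and interchange the two blocks of coordinates.

\medskip

\textbf{Corners.} Let $\Omega\subseteq\rd$ be non-empty, open and bounded. Let
$\Omega_i$ be its projection onto the first $i$ coordinates, so that
$\Omega_0$ is a point. For $u\in\Omega_{i-1}$ put
$m_i(u)=\inf\{v:(u,v)\in\Omega_i\}$.

\begin{definition}
The set $\Omega$ has a \emph{lower corner} if there are sets $E_0=\Omega_0$
and
\[
 E_i=\{(u,v):u\in E_{i-1},\ m_i(u)<v<m_i(u)+h_i(u)\}\subseteq\Omega_i
 \qquad(1\leq i\leq d)
\]
such that $m_i$ and $h_i>0$ are continuous on $E_{i-1}$. It has \emph{two
corners} if, after an invertible linear change of variables, both $\Omega$
and $-\Omega$ have a lower corner.
\end{definition}

This condition concerns only two opposite, arbitrarily thin caps of $\Omega$.
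The rest of $\Omega$ is arbitrary. For $d=1$ it says that $\Omega$ has a first
and a last component.

\begin{lemma}\label{corners}
A non-empty bounded open set has two corners if it is convex, or
semialgebraic, or a domain with $C^2$ boundary.
\end{lemma}

\begin{proof}
If $\Omega$ is convex, take $E_i=\Omega_i$. Then $m_i$ is convex and
$m_i+h_i$ is concave, so both are continuous.

If $\Omega$ is semialgebraic, take a cylindrical cell decomposition adapted to
$\Omega$, see~\cite{BCR}. Above an open cell $E_{i-1}\subseteq\Omega_{i-1}$,
the set $\Omega_i$ is a finite union of graphs of continuous functions and of
bands between them. Since $\Omega_i$ is open, the lowest of these cells is a
band, and we take it as $E_i$. Both arguments also apply to $-\Omega$.

In the third case, let the first axis be parallel to a diameter of $\Omega$.
The principal curvatures are positive at both ends of the diameter. So thin
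caps at these ends are convex, and the first case applies to them.
\end{proof}

\section{Generic Sufficiency of the Density Condition}

Our first result holds in every dimension.

\begin{tm}\label{main}
Let $g\in M^1(\rd)$, $g\neq0$. Assume that $\Omega=\{t:g(t)\neq0\}$ is bounded
and has two corners. Then the following hold.
\begin{itemize}
\item[(i)] The frame set $\cF(g)$ is open and dense in $\cL_{<1}$.
\item[(ii)] For a dense set of lattices in $\cL_{<1}$, the system
$\cG(g,\Lambda)$ is a frame with a compactly supported dual window in
$M^1(\rd)$.
\end{itemize}
\end{tm}

On the line we can also treat windows with unbounded support, and windows
whose zeros accumulate at the ends of the support.

\begin{tm}\label{line}
Let $g\in M^1(\bR)$, $g\neq0$. Assume that $|g(t)|\leq Ce^{-\rho|t|}$ for some
$C,\rho>0$ and that $\operatorname{supp}g$ is an interval, bounded or not.
Then $\cF(g)$ is open and dense in $\cL_{<1}$.
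\end{tm}

The Fourier transform maps $\cF(g)$ onto $\cF(\hat g)$ by a rotation of phase
space. So the conclusion about the frame set also holds when $\hat g$
satisfies the hypotheses. We single out the most familiar cases.

\begin{cor}\label{list}
Let $g\in M^1(\rd)$, $g\neq0$, be one of the following.
\begin{itemize}
\item[(a)] A compactly supported piecewise polynomial with finitely many
polyhedral pieces, such as a B-spline, a box spline or a finite element.
\item[(b)] A function that is non-zero precisely on the interior of a convex
body.
\item[(c)] For $d=1$: a totally positive function, a rational function, or a
function such that $g$ and $\hat g$ decay exponentially, for instance a
Hermite function.
\end{itemize}
Then $\cG(g,\Lambda)$ is a frame for an open dense set of lattices with
$\vol(\Lambda)<1$. It is a Riesz sequence for an open dense set of lattices
with $\vol(\Lambda)>1$.
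\end{cor}

\begin{proof}
Cases (a) and (b) follow from Lemma~\ref{corners} and Theorem~\ref{main}. In
case (c) we use Theorem~\ref{line}. An integrable totally positive function is
log-concave, so it decays exponentially and its support is an interval. The
Fourier transform of an integrable rational function is a decaying exponential
polynomial on each half-line. If $\hat g$ decays exponentially, then $g$ is
analytic and its support is $\bR$. The last assertion follows from the duality
between frames and Riesz sequences~\cite[Thm.~3.1]{G07}, because passing to
the adjoint lattice is a homeomorphism of $\cL$ that inverts the volume.
\end{proof}

\textbf{Discussion of Theorems~\ref{main} and~\ref{line}.}

1. For these windows the closure of $\cF(g)$ is exactly the set
$\{\vol(\Lambda)\leq1\}$ permitted by the density theorem. Thus the density
condition is the only obstruction that survives all small perturbations of
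the lattice. In particular, each of these windows generates lattice frames
with redundancy arbitrarily close to one.

2. Exceptional lattices cannot be avoided. For $d\geq2$ they exist for every
window in $M^1$ by~\cite{DLT}, and simple examples for $d=1$ are given in
Section~6. For general separated sets in the plane, density is sufficient only
for Gaussians~\cite{BM}.

3. The hypothesis of Theorem~\ref{main} involves only the set where $g$
vanishes. The window may be complex-valued, and its support may be
disconnected or arbitrarily small. In contrast, a separable lattice can give a
frame only if the translates of the support cover $\rd$. The translation
parameters of a generic lattice are dense in $\rd$, and this restriction
disappears.

\section{Proof of Theorem~\ref{main}}

A linear change of variables in $\rd$ acts on $\cL$ by a volume-preserving
homeomorphism, and it respects frames and dual windows. So we assume that
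$\Omega$ and $-\Omega$ have lower corners.

\subsection{Plan of the Proof}
We choose $\Delta$ and $\Gamma$ so that the corners turn \eqref{RS} into a
recursion that runs in both directions. The solution spaces then become
finite-dimensional, and an irrational translation makes their dimension
independent of $t$. Irrational rotations have been used to propagate rank
information in \cite{DS,BKL,BK}. Here we do not compute the rank at any point.
Instead we move the shear around a loop and compare two winding numbers. This
step is modelled on the classical proof that a continuous Zak transform has a
zero~\cite{Jan}, \cite[Ch.~8]{book}.

\subsection{Lattices Adapted to the Corners}

\begin{lemma}\label{adapt}
Let $0<\kappa<1$ and $\eps>0$. There are a lattice
$\Gamma=\delta_1\bZ\times\dots\times\delta_d\bZ$ with $0<\delta_i<\eps$, a
vector $\nu$ with $\nu\cdot\Gamma=\bZ$, and open sets
$Q_+,Q_-\subseteq\Omega$ such that, with $\Delta=\kappa\Gamma$,
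\begin{gather}
 Q_\pm+\Delta=\rd,\label{C1}\\
 u\in Q_\pm,\quad y\in\Gamma\setminus\{0\},\quad u+y\in\Omega
 \quad\Longrightarrow\quad\pm\,\nu\cdot y<0 .\label{C2}
\end{gather}
\end{lemma}

\begin{proof}
Put $c=(1-\kappa)/3$ and $Q_0=E_0$. Suppose that $Q_{i-1}$ is open and has
compact closure in $E_{i-1}$. Choose
$0<\delta_i<\min(\eps,\inf_{Q_{i-1}}h_i)$ and set
\[
 Q_i=\{(u,v):u\in Q_{i-1},\ c\delta_i<v-m_i(u)<(1-c)\delta_i\}.
\]
This set is open and has compact closure in $E_i$. Carry out the construction
simultaneously for $-\Omega$, with the same numbers $\delta_i$, and call the
resulting sets $Q_i'$. Let $Q_-=Q_d$ and $Q_+=-Q_d'$.

The fibres of $Q_i$ over $Q_{i-1}$ have length
$(1-2c)\delta_i>\kappa\delta_i$. This gives \eqref{C1}, one coordinate after
another.

Let $u\in Q_-$, and let $y_i$ be the first non-zero coordinate of
$y\in\Gamma$. If $y_i<0$, then $u_i+y_i<m_i(u_1,\dots,u_{i-1})$, and so
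$u+y\notin\Omega$. Hence $u+y\in\Omega$ forces $y_i>0$. For $u\in Q_+$ it
forces $y_i<0$. Finally take
$\nu=(n^{d-1}/\delta_1,\dots,n/\delta_{d-1},1/\delta_d)$ with a large integer
$n$. Then $\nu\cdot y$ has the sign of $y_i$ for each of the finitely many
non-zero $y\in\Gamma\cap(\Omega-\Omega)$. This proves \eqref{C2}.
\end{proof}

\subsection{Only Finitely Many Shears Fail}
We consider the following data.
\begin{itemize}
\item A vector $\nu$ and lattices $\Gamma=\Gamma_0\oplus\bZ b$ and
$\Delta=\Delta_0\oplus\bZ a$ in $\rd$. Here $\Gamma_0$ and $\Delta_0$ are
commensurable lattices in the hyperplane $\nu^\perp$, $\nu\cdot b=1$, and
$\bZ a+\Gamma$ is dense in $\rd$.
\item Open sets $Q_\pm\subseteq\Omega$ that satisfy \eqref{C1} and
\eqref{C2}.
\item A matrix $B$ with $y\cdot Bx\in\bQ$ for all $x\in\Delta$ and
$y\in\Gamma$.
\end{itemize}
For $s\in\bR$ put $B_s=B+s\,\nu\nu^T/(\nu\cdot a)$.

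\begin{prop}\label{core}
For all but finitely many $s$ modulo $1$, the system
$\cG(g,\Lambda(\Delta,\Gamma,B_s))$ is a frame with a compactly supported dual
window in $M^1$.
\end{prop}

\begin{proof}
Define the integers $j(y)=\nu\cdot y$ for $y\in\Gamma$ and
$k(x)=\nu\cdot x/(\nu\cdot a)$ for $x\in\Delta$. For $t\in\rd$ and
$w\in\bC^*$ consider the matrix
\[
 R_{t,w}(x,y)=\overline{g(t+y-x)}\,e(-y\cdot Bx)\,w^{j(y)k(x)},
 \qquad x\in\Delta,\ y\in\Gamma .
\]
For $w=e(-s)$ it is the matrix of \eqref{RS} with the shear $B_s$. Its rows
have finite support, so it acts on arbitrary sequences.

Let $P=n(\Gamma_0\cap\Delta_0)$, where $n$ is a common denominator of the
numbers $y\cdot Bx$. Then $P$ has finite index in $\Gamma_0$, and
\begin{equation}\label{per}
 R_{t,w}(x+p,y+p)=R_{t,w}(x,y)\qquad\text{for }p\in P .
\end{equation}
The pairs $\zeta=(\chi,w)$, where $\chi:P\to\bC^*$ is a homomorphism, form an
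algebraic torus $(\bC^*)^d$. We study the spaces
\[
 N(t,\zeta)=\{f\in\bC^\Gamma:R_{t,w}f=0,\ f(\cdot+p)=\chi(p)f
 \text{ for all }p\in P\}.
\]

\textbf{Step 1: the recursion.}
Choose an integer $L\geq1$ with $|\nu\cdot y|\leq L$ on $\Omega-\Omega$. Let
$S$ be a set of representatives of $\{y\in\Gamma:0\leq j(y)<L\}$ modulo $P$.
It is finite.

Given $y_0\in\Gamma$, by \eqref{C1} there is $x\in\Delta$ with
$t+y_0-x\in Q_+$. The entry $R_{t,w}(x,y_0)$ is a non-zero multiple of a power
of $w$. By \eqref{C2}, all other non-zero entries of row $x$ lie in columns
$y$ with $j(y_0)-L\leq j(y)<j(y_0)$. So this row expresses $f(y_0)$ by values
of $f$ on the $L$ preceding layers. In the same way, $Q_-$ gives a row that
expresses $f(y_0)$ by the $L$ following layers. We call these rows
\emph{corner rows}.

By induction on $|j(y)|$, every $f\in N(t,\zeta)$ satisfies
\[
 f(y)=\ell_{y,t,\zeta}(f|_S),
\]
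where $\ell_{y,t,\zeta}$ is a linear form on $\bC^S$ whose coefficients are
Laurent polynomials in $\zeta$. In particular, we may regard $N(t,\zeta)$ as a
subspace of $\bC^S$. For each $y$ only finitely many corner rows are involved.
Since $Q_\pm$ are open, the same rows can be used for all $t$ near a given
point, and then $\ell_{y,t,\zeta}$ is continuous in $(t,\zeta)$. We draw two
conclusions.

\begin{itemize}
\item[(A)] Let $(t_m,\zeta_m)\to(t,\zeta)$ and $f_m\in N(t_m,\zeta_m)$. If
$f_m|_S$ converges, then $f_m$ converges pointwise to an element of
$N(t,\zeta)$. Applied to orthonormal bases, this shows that
$\dim N(t,\zeta)$ is upper semicontinuous.
\item[(B)] Fix $t$ and insert $f(y)=\ell_{y,t,\zeta}(v)$ into the equations
that define $N(t,\zeta)$. This describes $N(t,\zeta)\subseteq\bC^S$ by linear
equations in $v$ whose coefficients are Laurent polynomials in $\zeta$. Hence
the sets $\{\zeta:\dim N(t,\zeta)\geq m\}$ are algebraic.
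\end{itemize}

\textbf{Step 2: the dimension does not depend on $t$.}
For $y_0\in\Gamma$ define
\[
 (Uf)(y)=e(y\cdot Ba)\,w^{-j(y)}f(y),\qquad (V_{y_0}f)(y)=f(y+y_0).
\]
Direct substitution gives
\begin{equation}\label{cov}
\begin{aligned}
 (R_{t+a,w}Uf)(x+a)&=(R_{t,w}f)(x),\\
 (R_{t+y_0,w}V_{y_0}f)(x)&=e(y_0\cdot Bx)\,w^{-j(y_0)k(x)}(R_{t,w}f)(x).
\end{aligned}
\end{equation}
Both operators commute with the translations by $P$, because $j(p)=0$ and
$p\cdot Ba\in\bZ$. Thus $U$ maps $N(t,\zeta)$ isomorphically onto
$N(t+a,\zeta)$, and $V_{y_0}$ maps it isomorphically onto $N(t+y_0,\zeta)$.

The set $\{t:\dim N(t,\zeta)\geq m\}$ is closed by (A) and invariant under the
dense group $\bZ a+\Gamma$. So it is empty or equal to $\rd$. Therefore
$r(\zeta)=\dim N(t,\zeta)$ is independent of $t$.

\textbf{Step 3: the winding number.}
Let $\zeta(\tau)=(\chi(\tau),w(\tau))$, $\tau\in\bT$, be a loop on which
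$r(\zeta)$ has a constant value $r\geq1$. We claim that $w(\tau)$ has winding
number zero about the origin.

By (A), the $r$-dimensional subspaces $N(t,\zeta(\tau))$ of $\bC^S$ depend
continuously on $(t,\tau)$. They form a complex vector bundle over
$\rd\times\bT$. This bundle is trivial, because the base is homotopy
equivalent to a circle and $\mathrm{GL}(r,\bC)$ is connected. Choose a
continuous basis. By (A), the values of the basis vectors at each
$y\in\Gamma$ are continuous in $(t,\tau)$.

With respect to these bases, let $u(t,\tau)$ and $v(t,\tau)$ be the
determinants of $U$ and $V_b$ on $N(t,\zeta(\tau))$. These functions are
continuous and have no zeros. Since $j(b)=1$, we have
$V_bU=e(b\cdot Ba)\,w^{-1}\,UV_b$. Taking determinants, we find
\begin{equation}\label{wind}
 v(t+a,\tau)\,u(t,\tau)=e(r\,b\cdot Ba)\,w(\tau)^{-r}\,u(t+b,\tau)\,v(t,\tau).
\end{equation}
The winding numbers of $u(t,\cdot)$ and $v(t,\cdot)$ do not depend on $t$,
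because $\rd$ is connected. So they cancel in \eqref{wind}, and the claim
follows.

\textbf{Step 4: finitely many exceptions.}
Let $\mathcal E$ be the set of $w\in\bC^*$ such that $r(\chi,w)\geq1$ for some
$\chi$. Suppose that $\mathcal E$ is infinite. Then $w$ takes infinitely many
values on one of the sets $\{\zeta:r(\zeta)=m\}$, $1\leq m\leq|S|$. By (B)
this set is locally closed in the Zariski topology. It therefore contains an
irreducible, locally closed algebraic curve on which $w$ is not constant.

The smooth part of this curve is a compact Riemann surface with finitely many
points removed. The function $w$ extends to a non-constant meromorphic
function on the compact surface, so it has a zero. A small circle around this
zero lies in the curve, and $w$ has non-zero winding number on it. This
contradicts Step~3. Hence $\mathcal E$ is finite.

From now on we fix $s$ with $w=e(-s)\notin\mathcal E$ and write $R_t=R_{t,w}$.

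\textbf{Step 5: the frame property.}
Let $\mathcal M_t$ be the space of finitely supported sequences on $\Gamma$
modulo the linear span of the rows of $R_t$. By \eqref{per} it is a module
over the ring $\bC[P]$ of Laurent polynomials. The corner rows show that it is
generated by the unit vectors $\mathbf e_y$, $y\in S$.

If $\mathcal M_t\neq0$, then it has a simple quotient. By the Nullstellensatz
this quotient is $\bC$, with $P$ acting through a homomorphism $\chi$. The
images $f(y)\in\bC$ of the vectors $\mathbf e_y$ then form a non-zero element
of $N(t,(\chi,w))$. This is impossible, since $w\notin\mathcal E$.

Hence every $\mathbf e_y$ is a finite linear combination of rows of $R_t$. In
particular, $R_t$ is one-to-one for every $t$, and Lemma~\ref{crit} shows that
we have a frame.

\textbf{Step 6: the dual window.}
Call $(t_0,y)$ \emph{good} if, for $t$ near $t_0$, we can write
$\mathbf e_y=\sum_xc_x(t)R_t(x,\cdot)$ with finitely many functions $c_x$ that
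agree near $t_0$ with functions in $M^1$. We show that all pairs are good.

Let $\mathrm{rk}_m(t)$ be the rank of the rows $R_t(x,\cdot)$ with
$|x|\leq m$. Let $\mathrm{rk}_m'(t)$ be the rank of these rows together with
the vectors $\mathbf e_y$, $y\in S$. Each of these functions is bounded and
lower semicontinuous, hence locally constant on a dense open set. By Baire's
theorem there is a point $t_1$ near which each of them is constant. By Step~5,
$\mathrm{rk}_m(t_1)=\mathrm{rk}_m'(t_1)$ for some $m$.

So on a neighbourhood $O$ of $t_1$ the vectors $\mathbf e_y$, $y\in S$, are
combinations of a fixed set of independent rows. By Cramer's rule the
coefficients are quotients of polynomials in translates of $\bar g$, with a
non-vanishing denominator. By Wiener's lemma they belong locally to $M^1$.
Thus $(t_0,y)$ is good for $t_0\in O$ and $y\in S$. By \eqref{per} and the
corner rows this extends to all $y\in\Gamma$. By \eqref{cov} it then extends
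to all $t_0\in O+\bZ a+\Gamma=\rd$.

Choose $\psi\in C_c^\infty(\rd)$ with $\sum_{x\in\Delta}\psi(t-x)=1$. A smooth
partition of unity gives finitely many compactly supported $c_x\in M^1$ with
\[
 \sum_xc_x(t)R_t(x,y)=\psi(t)\,\delta_{y,0}.
\]
Put $\gamma(t)=\vol(\Gamma)^{-1}\sum_xc_x(t+x)$. Since
$R_t(x+x',y)=e(-y\cdot B_sx')R_{t-x'}(x,y)$, we obtain
\[
 \vol(\Gamma)\sum_{x\in\Delta}\gamma(t-x)R_t(x,y)
 =\sum_{x'\in\Delta}e(-y\cdot B_sx')\,\psi(t-x')\,\delta_{y,0}=\delta_{y,0}.
\]
For $f\in C_c^\infty$, Poisson summation over $\Gamma^*$ now gives
\[
 \sum_{\lambda}\langle f,\pi(\lambda)g\rangle\pi(\lambda)\gamma(t)
 =\vol(\Gamma)\sum_{x,y}\gamma(t-x)R_t(x,y)f(t+y)=f(t).
\]
The identity extends to $L^2$ because $g,\gamma\in M^1$.
\end{proof}

\subsection{Conclusion of the Proof}
Openness is Theorem~\ref{known}(b). Let $\mathcal U\subseteq\cL_{<1}$ be open
and non-empty. It contains a lattice of volume $\kappa^d$ with a rational
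number $\kappa<1$. Take $\eps$ from Theorem~\ref{KW}, and then take $\Gamma$,
$\nu$ and $Q_\pm$ from Lemma~\ref{adapt}. There is a matrix $B'$ with
$\Lambda(\kappa\Gamma,\Gamma,B')\in\mathcal U$.

Write $\Gamma=\Gamma_0\oplus\bZ b$ with $\Gamma_0=\Gamma\cap\nu^\perp$ and
$\nu\cdot b=1$. By Kronecker's theorem there are vectors $a$ arbitrarily close
to $\kappa b$ for which $\bZ a+\Gamma$ is dense. Put
$\Delta=\kappa\Gamma_0\oplus\bZ a$. Condition \eqref{C2} does not involve
$\Delta$. Condition \eqref{C1} persists for $a$ close to $\kappa b$, because
finitely many translates of a compact subset of the open set $Q_\pm$ cover a
neighbourhood of a closed fundamental domain of $\kappa\Gamma$.

Now choose $B$ close to $B'$ with $y\cdot Bx\in\bQ$ on $\Delta\times\Gamma$.
If both approximations are close enough, then
$\Lambda(\Delta,\Gamma,B_s)\in\mathcal U$ for all small $s$.
Proposition~\ref{core} yields (i) and (ii). \qed

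\section{Proof of Theorem~\ref{line}}

For $d=1$ we write $\Lambda(a,b,s)=\Lambda(a\bZ,b\bZ,s)$ and
$g_s(u)=\overline{g(u)}e^{\pi isu^2}$. The substitution
$f(jb)=e^{\pi is(t+jb)^2}c_j$ turns \eqref{RS} into
\begin{equation}\label{RS1}
 \sum_{j\in\bZ}g_s(t+jb-ka)\,c_j=0\qquad\text{for all }k\in\bZ .
\end{equation}

\subsection{Rational Lattices and Plan of the Proof}
Let $p<q$ be coprime positive integers, and let $a=p\delta$, $b=q\delta$ and
$\eta_0=\rho\delta/2$. We use a version of the Zibulski--Zeevi
matrix~\cite{ZZ}, namely the $q\times p$ matrix
\[
 Z(t,z,s)_{kj}=\sum_{n\equiv qj-pk\ (\mathrm{mod}\ pq)}g_s(t+n\delta)\,z^n,
 \qquad k\in\bZ/q\bZ,\ j\in\bZ/p\bZ .
\]
It is continuous in all variables and holomorphic in $z$ for
$|\log|z||<2\eta_0$. If $v$ is $p$-periodic, then $c_j=z^{qj}v_j$ solves
\eqref{RS1} exactly when $Z(t,z,s)v=0$. Put
\[
 \Sigma(t,s)=\{z:|\log|z||\leq\eta_0,\ \ker Z(t,z,s)\neq\{0\}\}.
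\]
The condition $z\in\Sigma(t,s)$ is closed in $(t,z,s)$. By analyticity,
$\Sigma(t,s)$ is either finite or the whole closed annulus. Replacing $t$ by
$t+\delta$ permutes the rows and columns of $Z$ and multiplies it by $z^{-1}$.
So $\Sigma(t,s)$ is $\delta$-periodic in $t$.

We call $(\delta,s)$ \emph{admissible} if
\begin{itemize}
\item[(F1)] $\Sigma(t,s)$ is empty for a dense set of $t$, and
\item[(F2)] $\Sigma(t,s)$ is finite for every $t$.
\end{itemize}
Lemmas~\ref{empty} and~\ref{finite} show that admissible pairs give a dense
set of lattices of volume $p/q$. We do not claim that these lattices give
frames. Lemma~\ref{perturb} shows that they do after a small change of $a$.

\subsection{Most Fibres Are Empty}
The next proof uses complex shears. Part (a) is an argument of tropical type.
Part (b) rests on the convexity of the components of the complement of an
amoeba, compare~\cite{GKZ}. The facts from several complex variables can be
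found in~\cite{Hor}.

\begin{lemma}\label{empty}
If $pq\delta$ is less than the length of $\operatorname{supp}g$, then
\textup{(F1)} holds for a dense set of $s\in\bR$.
\end{lemma}

\begin{proof}
The zeros of $g$ in its support form a closed, nowhere dense set. By Baire's
theorem, for a dense set of $t$ the progression $t+\delta\bZ$ avoids them. For
such $t$, the set $J=\{n:g(t+n\delta)\neq0\}$ is an interval in $\bZ$ with at
least $pq$ elements. We fix such a $t$ and show that the closed set
$\{s:\Sigma(t,s)\neq\emptyset\}$ has empty interior. The lemma then follows
from Baire's theorem, applied to a countable dense set of these $t$.

Put $A_n=\overline{g(t+n\delta)}$ and
\[
 \widetilde Z(z,w)_{kj}=\sum_{n\equiv qj-pk\ (\mathrm{mod}\ pq)}A_nz^nw^{n^2}.
\]
This matrix is holomorphic on $\bC^*\times\bD$ and continuous on
$\{|\log|z||<2\eta_0\}\times\overline{\bD}$. Moreover,
\begin{equation}\label{ZZt}
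 Z(t,z,s)=e^{\pi ist^2}\,
 \widetilde Z\big(e(st\delta)z,\ e^{\pi is\delta^2}\big).
\end{equation}
Let $X$ be the analytic subset of $\bC^*\times(\bD\setminus\{0\})$ on which
$\widetilde Z$ has a non-trivial kernel.

\smallskip
(a) \emph{For every $K\geq1$ there is $r_K\in(0,1)$ such that $X$ does not
meet}
\[
 G_K=\{(z,w):0<|w|<r_K,\ |\log|z||<K|\log|w||\}.
\]

Otherwise there are $(z_m,w_m)\in X$ with $w_m\to0$ and
$\log|z_m|/\log|w_m|\to\mu\in[-K,K]$. Take kernel vectors $v^{(m)}$ of maximum
norm one and view them as $p$-periodic sequences. After passing to a
subsequence, the limits $u_j=\lim\log|v_j^{(m)}|/\log|w_m|\in[0,\infty]$
exist, and some $u_j$ is zero.

For $k\in\bZ$ let $I_k=\{j:qj-pk\in J\}$. This set contains $p$ consecutive
integers. With $n=qj-pk$, the $k$-th equation reads
\[
 \sum_{j\in I_k}A_nz_m^nw_m^{n^2}v_j^{(m)}=0 .
\]
Its $j$-th term has modulus $|w_m|^{\phi_k(j)+o(1)}$, where
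$\phi_k(j)=n^2+\mu n+u_j$. If $u_j=\infty$, the term is smaller than every
power of $|w_m|$. Each term is bounded by $C|w_m|^{n^2-K|n|}$, so the tails of
the series are negligible. The function $\phi_k$ has a finite minimum on
$I_k$. Since the sum vanishes, this minimum is attained at least twice. Let
$l_k<l_k'$ be the smallest and the largest minimizer.

We claim that $l_k'\leq l_{k+1}$. Suppose that $l=l_{k+1}<l'=l_k'$. The
numbers $ql-pk$ and $ql'-p(k+1)$ lie between $ql-p(k+1)\in J$ and
$ql'-pk\in J$. As $J$ is an interval, both $l$ and $l'$ belong to
$I_k\cap I_{k+1}$. Minimality gives the contradiction
\[
 0\geq\phi_k(l')+\phi_{k+1}(l)-\phi_k(l)-\phi_{k+1}(l')=2pq(l'-l)>0 .
\]
So $l_k$ is strictly increasing, and $l_{k+q}\geq l_k+q$. On the other hand,
everything is invariant under $(j,k)\mapsto(j+p,k+q)$, so $l_{k+q}=l_k+p$.
This contradicts $p<q$.

\smallskip
(b) \emph{The coordinate $w$ takes only countably many values on $X$.}

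By (a), $X$ has dimension at most one. It has countably many irreducible
components. So it suffices to show that $w$ is constant on each
one-dimensional component $D$.

The complement of $D$ in $\bC^*\times(\bD\setminus\{0\})$ is a domain of
holomorphy. It contains the connected Reinhardt domain $G=\bigcup_KG_K$, where
we take $r_K\leq r_1$. By Laurent expansion, holomorphic functions on $G$
extend to the logarithmically convex hull of $G$. This hull is
$\bC^*\times\{0<|w|<r_1\}$, because in logarithmic coordinates every ray along
which $|w|$ tends to zero eventually lies in $G$. It follows that
$|w|\geq r_1$ on $D$.

Hence $D$ is an analytic curve in $\bC^*\times\bD$. Let $R(z)\in[r_1,1]$ be
the largest radius for which $\{z\}\times\{|w|<R(z)\}$ misses $D$. By Hartogs'
theorem, $-\log R$ is subharmonic on $\bC^*$. It is bounded, so it is
constant. As $D$ is not empty, $R$ is a constant less than one. Thus $|w|$
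attains its minimum on $D$, and the maximum principle for $1/w$ shows that $w$
is constant on $D$.

\smallskip
(c) \emph{Passage to real shears.}

Suppose that $\Sigma(t,s)\neq\emptyset$ for all $s$ in an interval. Let
$\Phi_1,\dots,\Phi_M$ be the $p\times p$ minors of $\widetilde Z$. By
\eqref{ZZt}, for each $w$ in an open arc of $\bT$ the functions
$\Phi_i(\cdot,w)$ have a common zero with $|\log|z||\leq\eta_0$.

By (a), some minor, say $\Phi_1$, is not identically zero. A holomorphic
function that vanishes continuously on a boundary arc is zero. So
$\Phi_1(\cdot,w_0)\not\equiv0$ for some $w_0$ in the arc. Choose
$\eta_1\in(\eta_0,2\eta_0)$ and a small disc $W$ around $w_0$ such that
$\Phi_1(z,w)\neq0$ for $|\log|z||=\eta_1$ and $w\in W\cap\overline\bD$. For
$c\in\bC^M$ put
\[
 \mathrm{Res}_c(w)=\prod_z\ \sum_{i=1}^Mc_i\Phi_i(z,w).
\]
The product runs over the zeros of $\Phi_1(\cdot,w)$ in $|\log|z||<\eta_1$,
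with multiplicity.

The power sums of the factors are contour integrals. So $\mathrm{Res}_c$ is
continuous on $W\cap\overline\bD$ and holomorphic on $W\cap\bD$. It vanishes
on an arc, hence everywhere. For fixed $w$ it is a product of linear forms in
$c$, so one of these forms is zero. Thus the minors have a common zero for
every $w\in W\cap\bD$. This contradicts (b).
\end{proof}

\subsection{All Fibres Are Finite}

\begin{lemma}\label{finite}
Every non-empty, relatively open set $\mathcal U$ of lattices of volume $p/q$
contains a lattice $\Lambda(p\delta,q\delta,s)$ with $(\delta,s)$ admissible.
\end{lemma}

\begin{proof}
Let $\Lambda$ have volume $p/q$ and a basis $(\lambda_1,\lambda_2)$. The
operators $\pi(q\lambda_1)$ and $\pi(q\lambda_2)$ commute with $\pi(\Lambda)$.
Let $\sigma(\lambda_1,\lambda_2)\subseteq\bT^2$ be the set of their joint
eigenvalues on $\cK(\Lambda)$. A change of basis acts on this set by the
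corresponding automorphism of $\bT^2$, followed by a translation.

The condition $\chi\in\sigma(\lambda_1,\lambda_2)$ is closed in
$(\chi,\lambda_1,\lambda_2)$. To see this, shift a sequence of eigenvectors so
that \eqref{centered} holds, which does not change the eigenvalues. Then take
a weak$^*$ limit and use the strong continuity of $\pi$ on $M^1$.

For $\Lambda(p\delta,q\delta,s)$ take the basis $\lambda_v=(0,1/b)$,
$\lambda_h=(a,sa)$. We claim that
\begin{equation}\label{sigma}
 \sigma(\lambda_v,\lambda_h)=
 \big\{\big(e(t/\delta),\,e^{\pi is(pb)^2}z^{-pq}\big):
 t\in\bR,\ z\in\Sigma(t,s)\cap\bT\big\}.
\end{equation}
Indeed, $\pi(\lambda_v)^q$ is a scalar on each joint eigenspace. So this space
contains an eigenvector of $\pi(\lambda_v)$, which has the form
$\sum_jc_je^{\pi is(t+jb)^2}\delta_{t+jb}$. On such distributions
$\pi(q\lambda_v)$ acts as $e(t/\delta)$. The operator $\pi(q\lambda_h)$
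replaces $c_j$ by $e^{\pi is(pb)^2}c_{j-p}$. So the joint eigenvectors of this
form are those with $c_j=z^{qj}v_j$, where $|z|=1$ and $v$ is $p$-periodic.
This proves \eqref{sigma}.

By Theorem~\ref{KW} and Lemma~\ref{empty}, $\mathcal U$ contains a sheared
lattice with some empty fibre $\Sigma(t,s)$. For this lattice
$\sigma\neq\bT^2$, by \eqref{sigma} and the periodicity of $\Sigma$. By
closedness there are a ball $O\subseteq\bT^2$ and a bounded neighbourhood
$\mathcal V$ of its basis, among bases of volume $p/q$, such that
\[
 \sigma(\lambda_1,\lambda_2)\cap O=\emptyset\qquad
 \text{for all }(\lambda_1,\lambda_2)\in\mathcal V .
\]
We may assume that all these bases generate lattices in $\mathcal U$.

Apply Theorem~\ref{KW} and Lemma~\ref{empty} once more. For every sufficiently
small $\delta$ there is $s$ such that (F1) holds and
$\Lambda(p\delta,q\delta,s)$ has a basis
$(\lambda_1,\lambda_2)\in\mathcal V$. Write
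$\lambda_v=m_1\lambda_1+m_2\lambda_2$. Since $|\lambda_v|=1/(q\delta)$, we
have $|m_1|+|m_2|\to\infty$ as $\delta\to0$. So for small $\delta$ the
character $\chi\mapsto\chi_1^{m_1}\chi_2^{m_2}$ maps $O$ onto $\bT$.

If some $\Sigma(t,s)$ were the whole annulus, then by \eqref{sigma} the set
$\sigma(\lambda_1,\lambda_2)$ would contain a full level set of this
character. It would then meet $O$. Hence (F2) holds.
\end{proof}

\subsection{A Maximum Principle}
Exponential weights are a standard tool in spectral theory~\cite{CT}. We let
their rate vary slowly, so that it avoids the growth rates of all local
solutions.

\begin{lemma}\label{perturb}
If $(\delta,s)$ is admissible, then
$\Lambda\big(p\delta/(1+\eps),q\delta,s\big)\in\cF(g)$ for all sufficiently
small $\eps>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the rate.}
The set $\cH=\{(t,\log|z|):z\in\Sigma(t,s)\}$ is closed and $\delta$-periodic
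in $t$. Its fibres are finite, and they are empty over a dense open set $T$.
We construct a Lipschitz function $\eta:\bR\to[-\eta_0,\eta_0]$ whose graph
has positive distance from $\cH$ and which satisfies
$\pm\eta(t)\geq\eta_0/2$ for large $\pm t$.

By (F2), each $t$ has a neighbourhood $I$ and numbers $\eta^\pm$ with
$\pm\eta^\pm\in[\eta_0/2,\eta_0]$ such that $I\times\{\eta^\pm\}$ misses
$\cH$. By compactness and (F1), there is a $\delta$-periodic partition of
$\bR$ by points $\tau_i\in T$ such that each $[\tau_i,\tau_{i+1}]$ has such
numbers $\eta_i^\pm$, chosen periodically. On this interval take the value
$\eta_i^+$ if $i\geq0$ and the value $\eta_i^-$ if $i<0$. Replace each jump by
linear interpolation on a closed interval around $\tau_i$ that has a fixed
small length and lies in $T$. Only finitely many pieces occur modulo $\delta$,
so the resulting function has the required properties.

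\textbf{Step 2: the limit.}
Suppose that the assertion fails for a sequence $\eps\to0$. By
Lemma~\ref{crit}, for each such $\eps$ the system \eqref{RS1} with
$a=p\delta/(1+\eps)$ and $b=q\delta$ has a non-zero bounded solution $c$ for
some $t$. With $\theta_j=\theta_0+\eps bj$ and $\theta_0=(1+\eps)t$, the
system reads
\begin{equation}\label{slow}
 \sum_jg_s\Big(\frac{\theta_j+(qj-pk)\delta}{1+\eps}\Big)c_j=0
 \qquad\text{for all }k\in\bZ .
\end{equation}
Choose $\Psi$ with $\Psi(j+1)-\Psi(j)=q\,\eta(\theta_j)$. Then
$\Psi(j)\to+\infty$ as $j\to\pm\infty$. So $|c_j|e^{-\Psi(j)}$ attains a
positive maximum at some $j_*$.

Shifting $(j,k)$ by a multiple of $(p,q)$ only changes $\theta_0$. We may
therefore assume that $0\leq j_*<p$ and $c_{j_*}=1$. Then
\[
 |c_j|\leq e^{\Psi(j)-\Psi(j_*)}\leq e^{q\eta_0|j-j_*|}.
\]
Pass to a subsequence along which $j_*$ is constant, $c$ converges pointwise,
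$\theta_0\to\theta$ modulo $p\delta$, and $\eta(\theta_0)\to\eta_*$. By
Step~1, $(\theta,\eta_*)\notin\cH$. Since $\eta$ is Lipschitz, the limit of
$c$ satisfies
\[
 c_{j_*}=1,\qquad|c_j|\leq e^{q\eta_*(j-j_*)}\quad\text{for all }j\in\bZ .
\]
The system \eqref{slow} depends only on $\theta_0$ modulo $p\delta$. For fixed
$k$ and bounded $\theta_0$ its coefficients are
$O(e^{-2q\eta_0|j|})$, uniformly in $\eps$. By dominated convergence, the
limit solves \eqref{RS1} with $a=p\delta$, $b=q\delta$ and $t=\theta$.

\textbf{Step 3: the contradiction.}
The solutions of this last system with
$\sup_j|c_j|e^{-q\eta_*j}<\infty$ thus form a non-zero Banach space. The map
$c_j\mapsto e^{-pq\eta_*}c_{j+p}$ is an invertible isometry of it. We argue as
in Lemma~\ref{eigen}. Take approximate eigenvectors of norm one, shift them so
that the norm is almost attained in $[0,p)$, and pass to a pointwise limit.
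This gives an eigenvector. It has the form $c_j=z^{qj}v_j$ with
$|z|=e^{\eta_*}$ and $v$ $p$-periodic. Hence $(\theta,\eta_*)\in\cH$, a
contradiction.
\end{proof}

Every non-empty open subset of $\cL_{<1}$ contains a lattice of rational
volume $p/q<1$. By Lemmas~\ref{finite} and~\ref{perturb} it meets $\cF(g)$.
Together with Theorem~\ref{known}(b), this proves Theorem~\ref{line}. \qed

\section{Examples and Further Topics}

(a) Let $g$ be the B-spline of order $N\geq2$, so that $\Omega=(0,N)$. Its
integer translates form a partition of unity. For this reason
$\cG(g,\alpha\bZ\times\beta\bZ)$ is not a frame for $\beta=2,3,\dots$, however
small $\alpha$ is, see~\cite[Section~5]{G07}. Now let $\alpha<N$, and let
$\alpha\beta<1$ be irrational. Proposition~\ref{core} applies with
$a=\alpha$, $b=1/\beta$, $B=0$, $Q_-=(\eps,\alpha+2\eps)$ and $Q_+=N-Q_-$. It
shows that
\[
 \{(\alpha k,\ \beta(l+sk)):k,l\in\bZ\}\in\cF(g)
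\]
for all but finitely many $s$ modulo $1$. So the exceptional set in
Proposition~\ref{core} can be non-empty, but every small non-zero shear
removes this obstruction.

(b) Let $g(t)=\exp(-1/(r^2-|t|^2))$ for $|t|<r$ and $g(t)=0$ elsewhere in
$\rd$. The system over $\Lambda(\Delta,\Gamma,B)$ is incomplete whenever the
covering radius of $\Delta$ exceeds $r$. Nevertheless, for every $r>0$ the
window $g$ generates frames of redundancy arbitrarily close to one with
compactly supported dual windows. The construction in Step~6 of
Proposition~\ref{core} preserves smoothness, so these dual windows can be
taken in $C_c^\infty(\rd)$.

\medskip

\textbf{Several Windows at Once.} By Baire's theorem, countably many windows
from Theorems~\ref{main} and~\ref{line} have a dense $G_\delta$ set of frame
lattices in common. For example, over a generic planar lattice of volume less
than one, all Hermite functions and all B-splines of order at least two
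generate frames.

\medskip

\textbf{What Remains Open.} Our results concern density and not measure. We do
not know whether $\cL_{<1}\setminus\cF(g)$ is a null set for these windows.
The separable lattices are nowhere dense in $\cL$, so the results do not
decide the frame set problem for rectangular lattices.

We also do not know whether $\cF(g)$ is dense in $\cL_{<1}$ for \emph{every}
non-zero $g\in M^1(\rd)$. Both proofs need a form of unique continuation for
the solutions of \eqref{RS}. It comes from the corners in Section~4 and from
exponential decay in Section~5, and we have no substitute for a general
window.

\end{document}
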